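\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[Uniform local reflexivity]{Matrix levels and a uniform principle of local reflexivity for noncommutative $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The completely bounded norm of a mapping between $d$-dimensional subspaces of noncommutative $L^p$-spaces, $1\le p<\infty$, is shown to be attained, up to a factor $1+\e$, at a matrix level depending only on $p$, $d$ and $\e$. This is a uniform version of the strong local reflexivity theorem of Effros, Junge and Ruan. It extends that theorem to ultraproducts, and it implies that these subspaces form a compact set for the completely bounded Banach--Mazur distance. For $p\neq2$ the optimal level grows like the busy beaver function, so that no computable bound is possible. The proofs use a moment expansion for norms of tensors, a stable form of Clarkson's inequality, and the theorem $\mathrm{MIP}^*=\mathrm{RE}$.
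\end{abstract}
\maketitle

\section{Introduction}

The principle of local reflexivity allows one to move a finite-dimensional subspace of a second dual back into the original space with little distortion. For operator spaces it holds at each fixed matrix level \cite{GH}, but it may fail when all levels must be controlled at once, even for $C^*$-algebras \cite{EH}. It may also fail for the dual of a minimal operator space, as Zhao and Dong have recently shown \cite{ZD}.

Preduals of von Neumann algebras behave much better. Effros, Junge and Ruan \cite[Theorem 6.7]{EJR} proved that every such predual $R_*$ is \emph{strongly locally reflexive}. That is, given finite-dimensional subspaces $F\subseteq R^*$ and $N\subseteq R$ and $\e>0$, there is an injection $\varphi:F\to R_*$ with $\|\varphi\|_{cb},\|\varphi^{-1}\|_{cb}<1+\e$ which preserves the pairing with $N$ and fixes $F\cap R_*$.

Junge \cite{J} later related this result to a Fubini theorem. For $d$-tuples $x$ in $L^p(M)$ and $y$ in $L^p(N)$, write
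$$y\odot x=\sum_{k=1}^d y_k\otimes x_k\in L^p(N\overline\otimes M).$$
He showed that the two iterated ultralimits of $\|y(i)\odot x(j)\|_p$ agree for bounded families. By Grothendieck's double limit criterion, this is a \emph{weak} compactness property of the functions $y\mapsto\|y\odot x\|_p$. Neither theorem bounds the size of the matrices needed to compute a completely bounded norm. The corresponding question for isometries was studied by de la Salle \cite{S}, who obtained a fixed level when $p$ is an even integer.

We show that, on bounded tuples of matrices of arbitrary size, these functions form a precompact set in the \emph{uniform norm}. It follows that for $1\le p<\infty$, $d\in\mathbb N$ and $C>1$ there is a least integer $n=n_p(d,C)$ such that
\begin{equation}\label{main}
\|u\|_{cb}\le C\|u\|_n
\end{equation}
for all von Neumann algebras $M,N$, all $E\subseteq L^p(M)$ with $\dim E\le d$, and all $u:E\to L^p(N)$. Thus a single level, independent of the algebras and of the subspace, controls both $\varphi$ and $\varphi^{-1}$ above. We call this \emph{uniform local reflexivity}. From it we deduce strong local reflexivity for ultraproducts of preduals (Theorem \ref{SLR}); the theorem of \cite{EJR} is the case of a principal ultrafilter. We also find that the $d$-dimensional subspaces of noncommutative $L^p$-spaces form a compact set for the distance $d_{cb}$. The set of all $d$-dimensional operator spaces is not compact for $d\ge3$ \cite{P1}, and \eqref{main} fails for $p=\infty$.

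One would next hope for an explicit bound on the level. We have $n_2(d,C)=1$, but for every other $p$ no computable bound exists. Let $\BB(e)$ be the largest running time of a Turing machine with at most $e$ states which halts on the empty tape. This \emph{busy beaver function} eventually exceeds every computable function \cite{Ra}. For $p\ne2$ and any $C>1$ we obtain a computable function $\Phi$ with
\begin{equation}\label{growth}
\BB(e)<n_p(\Phi(e),C),\qquad n_p(d,C)\le\BB(\Phi(d))
\end{equation}
for all $e$ and $d$. For preduals, $n_1(5,1+1/q)$ has the same growth as a function of $q$. For fixed $d$ and $p\ne1,2$, we prove only the upper bound as $C\to1$.

The estimates \eqref{growth} also hold for the least $m=m_p(d,C)$ such that every subspace of the Schatten class $S_p$ of dimension at most $d$ is $C$-completely isomorphic to a subspace of $S_p^m$. Here the lower bound holds even for Banach space embeddings. Naor, Pisier and Schechtman \cite{NPS} asked whether polynomial $m$ suffices for bounded distortion in $S_1$, and the answer is therefore negative. An exponential lower bound for distortion close to $1$ was obtained by Regev and Vidick \cite{RV}. As in their work, we use near equalities between norms to force algebraic relations.

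Section 2 contains the moment expansion, and \eqref{main} is proved in Section 3. Local reflexivity and compactness are treated in Section 4. The qualitative results could also be approached through the modular theory of ultraproducts \cite{Ray,AH}; our direct argument gives the upper bound in \eqref{growth} as well. Section 5 concerns Clarkson's inequality. In Sections 6 and 7 we combine it with the theorem of Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY} to prove the lower bounds.

Throughout, $1\le p<\infty$, and $L^p(M)$ is Haagerup's space with its natural operator space structure \cite{P2,JRX}. We use the following facts from \cite[Chapter 1]{P2}. The vector-valued Schatten classes $S_p^n[E]$ respect subspaces, and $S_p^n[L^p(M)]=L^p(M_n\otimes M)$, where $M_n$ carries the usual trace $\Tr$. For any mapping $u:E\to F$ of operator spaces,
$$\|u\|_n:=\|\id\otimes u:M_n(E)\to M_n(F)\|=\|\id\otimes u:S_p^n[E]\to S_p^n[F]\|.$$
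In particular, if $x$ is an Auerbach basis of $E$ and $y$ is a tuple in $M_n$, then
\begin{equation}\label{auer}
\max_k\|y_k\|_p\le\|y\odot x\|_{S_p^n[E]}.
\end{equation}
With the conventions of \cite{EJR} we have $R_*=L^1(R^{\mathrm{op}})$ and $S_1^n[R_*]=M_n(R)_*$. A \emph{POVM} is a finite family of positive matrices with sum $1$.

\section{Graded tuples and their moments}

In this section $(M,\tau)$ and $(N,\sigma)$ are von Neumann algebras with faithful normal finite traces. A \emph{grading} of $M$ is a family $(e_j)_{j\in\mathbb Z}$ of orthogonal projections with sum $1$, all but finitely many of them zero, such that $h=\sum2^je_j$ satisfies $\tau(h)\le1$. A \emph{graded tuple} $\ba=(h;a_1,\dots,a_d)$ consists of a grading and $d$ contractions in $M$. Its \emph{realization} in $L^p(M)$ is the tuple $x_k=h^{1/2p}a_kh^{1/2p}$. H\"older's inequality gives $\|x_k\|_p\le1$.

\begin{lemma}\label{realize}
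If $x_1,\dots,x_d\in M$ and $\|x_k\|_p\le1$, then $x/6d$ is the realization of a graded tuple.
\end{lemma}

\begin{proof}
Let $D=\eta1+\sum_k(|x_k|+|x_k^*|)$, with $\eta>0$ so small that $\|D\|_p\le3d$. Let $e_j$ be the spectral projection of $(D/6d)^p$ for $(2^{j-1},2^j]$. Then $\tau(h)\le2\tau((D/6d)^p)\le1$, and $|x_k|,|x_k^*|\le D\le6d\,h^{1/p}$. We have $x_k=|x_k^*|^{1/2}v_k|x_k|^{1/2}$ with $v_k$ a partial isometry. Hence $(6d)^{-1}h^{-1/2p}x_kh^{-1/2p}$ is a product of three contractions.
\end{proof}

Given a grading and $a\in M$, put $a^{(m)}=\sum_je_{j+m}ae_j$. Then $\|a^{(m)}\|\le\|a\|$ and $ha^{(m)}=2^ma^{(m)}h$. Given an integer $B\ge2$, put $Q_s=e_s+\dots+e_{s+B-1}$ and define the Fej\'er mean
\begin{equation}\label{fejer}
\mathcal F(a)=\sum_{|m|<B}\Big(1-\frac{|m|}B\Big)a^{(m)}=\frac1B\sum_{r=0}^{B-1}\ \sum_{s\equiv r\ (\mathrm{mod}\ B)}Q_saQ_s .
\end{equation}
This is an average of pinchings, so $\|\mathcal F(a)\|\le\|a\|$.

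\begin{lemma}\label{band}
If $z=h^{1/2p}ah^{1/2p}$, then
$$\|z-\mathcal F(z)\|_p\le\frac{17p^2}B\|a\|,\qquad \|\mathcal F(z)\|_p^p\le\frac1B\sum_s\|Q_szQ_s\|_p^p\le\|z\|_p^p.$$
\end{lemma}

\begin{proof}
We have $z^{(m)}=2^{-m/2p}h^{1/p}a^{(m)}=2^{m/2p}a^{(m)}h^{1/p}$, and thus $\|z^{(m)}\|_p\le2^{-|m|/2p}\|a\|$. The first estimate follows since $\sum_m|m|2^{-|m|/2p}\le8p^2/(\log2)^2$. Each pinching in \eqref{fejer} is contractive on $L^p$, and $\|\cdot\|_p^p$ is convex and additive over diagonal blocks. This gives the second estimate.
\end{proof}

A \emph{word} is a formal product of symbols $a_k^{(m)}$ and $(a_k^{(m)})^*$. We may evaluate a word $\alpha$ at any graded tuple $\ba$, and we define the \emph{moment} $\mu_\alpha(\ba)=\tau(\alpha(\ba)h)$. Note that $|\mu_\alpha(\ba)|\le1$, and that moments do not involve $p$.

\begin{proposition}\label{moments}
From positive integers $P,d,q$ one can compute a finite set $\cW$ of words and an integer $\Lambda$ with the following property. For each $p\in[1,P]$ there are scalars $c_{\beta,\alpha}$ with $\sum|c_{\beta,\alpha}|\le\Lambda$ such that
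$$\Big|\,\|y\odot x\|_p^p-\sum_{\alpha,\beta\in\cW}c_{\beta,\alpha}\mu_\beta(\bb)\mu_\alpha(\ba)\Big|\le\frac1q$$
whenever $x$ and $y$ are the realizations of graded $d$-tuples $\ba$ in $(M,\tau)$ and $\bb$ in $(N,\sigma)$.
\end{proposition}

\begin{proof}
Write $\bb=(g;b_1,\dots,b_d)$ and $\mathrm{tr}=\sigma\otimes\tau$. The element $G=g\otimes h=\sum2^sE_s$ defines a grading $(E_s)$ of $N\overline\otimes M$, and we let $Q_s$ refer to this grading. Put $B=102qP^3d^P$ and
$$w=\sum_k\mathcal F(b_k)\otimes\mathcal F(a_k),\qquad z=G^{1/2p}wG^{1/2p},\qquad A=\frac1B\sum_s\|Q_szQ_s\|_p^p.$$
Then $\|w\|\le d$. Lemma \ref{band}, applied in $M$ and $N$, gives $\|z-y\odot x\|_p\le34p^2d/B$. Applied in $N\overline\otimes M$, it gives $|A^{1/p}-\|z\|_p|\le17p^2d/B$. Both $A^{1/p}$ and $\|y\odot x\|_p$ are at most $d$, so
$$\big|A-\|y\odot x\|_p^p\big|\le51p^3d^p/B\le1/2q.$$

The operators
$$z_s=2^{-s/p}Q_szQ_s=\sum_{0\le i,j<B}2^{(i+j)/2p}E_{s+i}wE_{s+j}$$
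have norm at most $2^Bd$. Let $\phi$ be a Bernstein polynomial which approximates $t^{p/2}$ within $1/2q$ on $[0,4^Bd^2]$; then $\phi(0)=0$. For $1\le p\le P$ these functions have an explicit common bound and modulus of continuity. Thus the degree and the coefficients of $\phi$ have bounds computable from $P,d,q$. Since $\sum_s2^s\,\mathrm{tr}(Q_s)\le2\,\mathrm{tr}(G)\le B$, we get
$$\Big|A-\frac1B\sum_s2^s\,\mathrm{tr}\,\phi(z_s^*z_s)\Big|\le\frac1{2q}.$$

Now $E_{s+i}wE_{s+j}=w^{(i-j)}E_{s+j}=E_{s+i}w^{(i-j)}$, where
$$w^{(m)}=\sum_k\ \sum_{m'+m''=m}\Big(1-\frac{|m'|}B\Big)_+\Big(1-\frac{|m''|}B\Big)_+b_k^{(m')}\otimes a_k^{(m'')}.$$
Consequently $\phi(z_s^*z_s)$ is a linear combination of terms $(\beta(\bb)\otimes\alpha(\ba))E_{s+j}$ with $0\le j<B$. The words have length at most $2\deg\phi$ and use only indices $|m|<B$. The coefficients do not depend on $s$, $\ba$ or $\bb$, and their number and size are computably bounded. Finally, $\sum_s2^sE_{s+j}=2^{-j}g\otimes h$, and so
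$$\sum_s2^s\,\mathrm{tr}\big((\beta(\bb)\otimes\alpha(\ba))E_{s+j}\big)=2^{-j}\mu_\beta(\bb)\mu_\alpha(\ba).\qedhere$$
\end{proof}

\section{Finite test sets and matrix levels}

By a \emph{matrix tuple} we mean a $d$-tuple of square matrices of a common size. The expansion just obtained lets us replace all bounded matrix tuples by finitely many.

\begin{theorem}\label{test}
There is a computable function $\Phi_0$ with the following property. If $P,d,q\in\mathbb N$ and $p\le P$, there is a finite set $\cT$ of matrix tuples of size at most $\BB(\Phi_0(P,d,q))$ such that, for each matrix tuple $y$ with $\max\|y_k\|_p\le1$, some $y'\in\cT$ satisfies
\begin{equation}\label{testeq}
\big|\,\|y\odot x\|_p-\|y'\odot x\|_p\big|\le\frac1q\max_k\|x_k\|_p
\end{equation}
for every von Neumann algebra $M$ and every $d$-tuple $x$ in $L^p(M)$.
\end{theorem}

\begin{proof}
Take $\cW$ and $\Lambda$ from Proposition \ref{moments}, with $q$ replaced by $q'=3(36d^2q)^P$. The moment vectors $(\mu_\beta(\bb))_{\beta\in\cW}$ lie in the cube $([-1,1]+i[-1,1])^\cW$. Partition this cube into rational boxes of diameter at most $1/2q'\Lambda$ in the supremum norm.

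Call a graded tuple in $(M_n,\Tr)$ \emph{rational} if its $h$ is diagonal and its contractions have entries in $\mathbb Q+i\mathbb Q$. An algorithm can list the rational tuples of all sizes and compute their moments exactly. Let $K$ be the number of boxes which contain the moment vector of a rational tuple. Consider the machine, with $P,d,q,K$ built in, which writes out the list until it has met $K$ different boxes. It halts, and its running time exceeds the size of every tuple that it has written. Since $K$ is at most the total number of boxes, the number of states of this machine has a computable bound $\Phi_0(P,d,q)$. Select one of the tuples it has written from each of the $K$ boxes, and let $\cT$ consist of their realizations multiplied by $6d$.

By Lemma \ref{realize}, $y/6d$ realizes some $\bb$. After a unitary conjugation, $\bb$ is a limit of rational tuples with the same grading. Hence some selected $\bb'$ has $|\mu_\beta(\bb)-\mu_\beta(\bb')|\le1/q'\Lambda$ for all $\beta\in\cW$. Let $y'\in\cT$ correspond to $\bb'$.

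Suppose first that $M$ has a faithful normal finite trace, that $x_k\in M$, and that $\max\|x_k\|_p=1$. By Lemma \ref{realize} and Proposition \ref{moments}, the $p$th powers of $\|y\odot x\|_p/36d^2$ and $\|y'\odot x\|_p/36d^2$ differ by at most $3/q'$. The numbers themselves then differ by at most $(3/q')^{1/P}$, which is \eqref{testeq}.

In general we may cut down by a projection and assume that $M$ is $\sigma$-finite. By Haagerup's reduction theorem \cite[Theorems 2.1 and 3.1]{HJX}, $L^p(M)$ lies in the closure of an increasing union of spaces $L^p(\mathcal R_j)$, where each $\mathcal R_j$ has a faithful normal finite trace. The inclusions come from subalgebras with state-preserving conditional expectations, so they remain isometric after tensoring with $M_n$. Since $y'$ does not depend on $x$, \eqref{testeq} extends by continuity.
\end{proof}

\begin{theorem}[Uniform local reflexivity]\label{level}
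Let $1\le p\le P$ and $q\in\mathbb N$.
\begin{itemize}
\item[(a)] Let $n=\BB(\Phi_0(P,d,q))$. For all von Neumann algebras $M,N$, every $E\subseteq L^p(M)$ with $\dim E\le d$, and every linear mapping $u:E\to L^p(N)$,
$$\|u\|_{cb}\le(1+2/q)\|u\|_n.$$
\item[(b)] For an arbitrary finite-dimensional operator space $E$, the same inequality holds for all $N$ and all $u:E\to L^p(N)$, with $n$ depending only on $E$, $p$ and $q$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $x$ be an Auerbach basis of $E$, padded with zeros if necessary. Let $\mathcal B$ be the set of matrix tuples $y$ with $\|y\odot x\|\le1$ which vanish in the padded positions. By \eqref{auer}, Theorem \ref{test} assigns some $y'\in\cT$ to each $y\in\mathcal B$. We may assume that $\|u\|_n=1$, so that $\|u(x_k)\|_p\le1$.

In case (a), we apply \eqref{testeq} to $u(x)$ and to $x$:
$$\|y\odot u(x)\|_p\le\|y'\odot u(x)\|_p+\tfrac1q\le\|y'\odot x\|_p+\tfrac1q\le1+\tfrac2q.$$
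In case (b), for each $y'$ that occurs we fix one $y''\in\mathcal B$ to which it is assigned, and we let $n$ be the largest size of these finitely many tuples. Then
$\|y\odot u(x)\|_p\le\|y''\odot u(x)\|_p+2/q\le1+2/q$.
\end{proof}

Exchanging the roles of the two tuples gives a uniform form of finite representability.

\begin{corollary}\label{embed}
If $p\le P$ and $q\ge4$, then $m_p(d,1+3/q)\le\BB(\Phi_0(P,d,q))$. For $p=1$ the same matrix size suffices for the $d$-dimensional subspaces of the predual of any QWEP von Neumann algebra.
\end{corollary}

\begin{proof}
Let $y$ be an Auerbach basis of a subspace of some $S_p^r$, padded as before. By \eqref{testeq} and \eqref{auer}, $\|x\odot y'\|_p$ lies between $(1\pm1/q)\|x\odot y\|_p$ for every matrix tuple $x$ vanishing in the padded positions. Thus $y_k\mapsto y_k'$ has complete distortion at most $(q+1)/(q-1)<1+3/q$. Finite-dimensional subspaces of $S_p$ embed almost completely isometrically in the spaces $S_p^r$ by truncation. For $p=1$ the same is true of subspaces of QWEP preduals \cite[Corollary 7.3]{EJR}.
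\end{proof}

\section{The local reflexivity principle for ultraproducts}

Let $\cU$ be an ultrafilter, which is allowed to be principal. An operator space ultraproduct $\prod_\cU L^p(M_i)$ embeds completely isometrically in a noncommutative $L^p$-space. This follows from Raynaud's theorem on ultrapowers \cite{Ray}, applied to $\bigoplus M_i$. A \emph{lifting} of a mapping $u:E\to\prod_\cU L^p(M_i)$ is a bounded family of linear mappings $u_i:E\to L^p(M_i)$ with $u(x)=(u_i(x))_\cU$. If $E$ is finite-dimensional, liftings exist, and compactness of the unit sphere of $M_n(E)$ gives
\begin{equation}\label{lift}
\lim_\cU\|u_i\|_n=\|u\|_n,\qquad \lim_\cU\|u_i^{-1}\|_n=\|u^{-1}\|_n\quad\text{if $u$ is injective}.
\end{equation}

\begin{theorem}\label{ultra}
For every finite-dimensional operator space $E$ we have the isometry
$$CB\Big(E,\prod_\cU L^p(M_i)\Big)=\prod_\cU CB(E,L^p(M_i)).$$
If $F\subseteq\prod_\cU L^p(M_i)$ is finite-dimensional and nonzero, every lifting $(\varphi_i)$ of the inclusion satisfies $\lim_\cU\|\varphi_i\|_{cb}=\lim_\cU\|\varphi_i^{-1}\|_{cb}=1$.
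\end{theorem}

\begin{proof}
With $n$ as in Theorem \ref{level}(b), \eqref{lift} gives
$\|u\|_{cb}\le\lim_\cU\|u_i\|_{cb}\le(1+2/q)\|u\|_n$,
and $q$ is arbitrary. For the second assertion, apply Theorem \ref{level}(a) in the same way to $\varphi_i$ and to $\varphi_i^{-1}$.
\end{proof}

\begin{corollary}
The $d$-dimensional subspaces of noncommutative $L^p$-spaces form a compact set for the metric $\log d_{cb}$.
\end{corollary}

\begin{proof}
Given a sequence $E_i\subseteq L^p(M_i)$ and a free ultrafilter, let $F=\prod_\cU E_i$. Auerbach bases provide a lifting by isomorphisms $\varphi_i:F\to E_i$, and thus $\lim_\cU d_{cb}(E_i,F)=1$.
\end{proof}

If \eqref{main} held for $p=\infty$ and all $C>1$, this argument would contradict \cite[Proposition 12]{P1}.

Now let $R_i$ be von Neumann algebras, and put $A=\prod_\cU R_i$ and $X=\prod_\cU(R_i)_*$. The pairing $\lim_\cU f_i(a_i)$ identifies $X$ completely isometrically with $zA^*$, where $z$ is a central projection of $A^{**}$ (see \cite{G} and \cite[\S5]{EJR}).

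\begin{theorem}\label{SLR}
Let $F\subseteq A^*$ and $N\subseteq A$ be finite-dimensional, and let $\e>0$. There are linear mappings $\varphi_i:F\to(R_i)_*$, defining a mapping $\varphi:F\to X$, such that
\begin{itemize}
\item[(a)] $\|\varphi_i\|_{cb},\|\varphi_i^{-1}\|_{cb}<1+\e$ for $\cU$-almost all $i$,
\item[(b)] $\langle\varphi(f),a\rangle=\langle f,a\rangle$ for all $f\in F$ and $a\in N$,
\item[(c)] $\varphi(f)=f$ for all $f\in F\cap X$.
\end{itemize}
\end{theorem}

\begin{proof}
Enlarging $F$, we may assume that $F=F_0\oplus F_1$ with $F_0=zF$ and $F_1=(1-z)F$. Choose $\delta>0$ with $(1+\delta)^3<1+\e$, and let $n=n_1(\dim F,1+\delta)$. Enlarge $N$ so that $M_n(N)$ is $(1+\delta)$-norming for $S_1^n[F]\subseteq M_n(A)^*$. Choose a finite net $\mathcal N$ in the unit ball of $S_1^n[F_1]$ so that
$$|\psi|:=\max_{f\in\mathcal N}\|(\id\otimes\psi)(f)\|\ge(1+\delta)^{-1}\|\psi\|_n$$
for every mapping $\psi$ from $F_1$ to an operator space. Let $Z_i$ and $Z$ be the spaces of linear mappings from $F_1$ to $(R_i)_*$ and to $X$, normed by $|\cdot|$. Then $Z=\prod_\cU Z_i$ and $Z_i^*=F_1\otimes R_i$.

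An element $t=(t_i)_\cU$ of $F_1\otimes A$ acts on $Z$ with norm $\|t\|=\lim_\cU\|t_i\|_{Z_i^*}$. It also pairs with the inclusion $\iota:F_1\to A^*$, and we claim that $|\langle\iota,t\rangle|\le\|t\|$. The space $Z_i$ lies isometrically in an $\ell^\infty$-sum of copies of $M_n(R_i)_*$ indexed by $\mathcal N$. By the Hahn--Banach theorem there are $\xi_{i,f}\in M_n(R_i)$ with
$$t_i=\sum_{f\in\mathcal N}\sum_{k,l}f_{kl}\otimes(\xi_{i,f})_{kl},\qquad\sum_f\|\xi_{i,f}\|=\|t_i\|_{Z_i^*}.$$
Passing to the ultraproduct, we obtain $\xi_f\in M_n(A)$ such that
$|\langle\iota,t\rangle|=|\sum_f\langle f,\xi_f\rangle|\le\sum_f\|\xi_f\|=\|t\|$, as claimed.

Thus $\iota$ defines a contractive functional on the finite-dimensional subspace $F_1\otimes N$ of $Z^*$. Helly's lemma \cite[Lemma 6.3]{EJR} provides $\psi\in Z$ with $|\psi|\le1+\delta$ which represents this functional. The mapping $\varphi=\id_{F_0}\oplus\psi$ satisfies (b) and (c). Since $z$ is central, $S_1^n[F]$ is the $\ell^1$-sum of $S_1^n[F_0]$ and $S_1^n[F_1]$, and so $\|\varphi\|_n\le(1+\delta)^2$. By (b) and the choice of $N$, $\|\varphi^{-1}\|_n\le1+\delta$. Both $F\subseteq(A^{**})_*$ and the $(R_i)_*$ lie in noncommutative $L^1$-spaces. Hence \eqref{lift} and Theorem \ref{level}(a) give (a) for any lifting of $\varphi$.
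\end{proof}

When $\cU$ is principal we have $A=R$ and $X=R_*$, and we recover \cite[Theorem 6.7]{EJR}.

\section{Almost orthogonal families and Clarkson's inequality}

The lower bounds require a stable version of the equality case of the Clarkson--McCarthy inequality \cite{McC}, with constants independent of the matrix size. We start from a form of Klein's trace inequality.

\begin{lemma}\label{klein}
For $r>0$, $r\ne1$, there is a constant $c\ge1$ with the following property. Let $Y_0,\dots,Y_{k-1}$ be positive matrices with mean $Z$, and let
$J=\sgn(r-1)\big(\frac1k\sum_j\Tr Y_j^r-\Tr Z^r\big)$.
Then for each $j$,
$$\|Y_j^{r/2}-Z^{r/2}\|_2^2+\|Y_j^{r/2}-Z^{(r-1)/2}Y_j^{1/2}\|_2^2\le ckJ,$$
where powers of $Z$ are taken on its support. In particular $J\ge0$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is invertible. For $s\ge0$ and $t>0$ put
$\kappa(s,t)=\sgn(r-1)(s^r-t^r-rt^{r-1}(s-t))$. There is a constant $c$ with
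$$(s^{r/2}-t^{r/2})^2+(s^{r/2}-t^{(r-1)/2}s^{1/2})^2\le c\,\kappa(s,t).$$
Indeed, we may take $t=1$ by homogeneity. Then $\kappa>0$ for $s\ne1$, and the ratio of the two sides has finite limits at $s=1$ and $s=\infty$.

Let $\mu_j(s,t)\ge0$ be the trace of the product of the eigenprojection of $Y_j$ for $s$ with that of $Z$ for $t$. Integrating the left side against $\mu_j$ gives the expression in the lemma. Since $\sum_j\Tr(Z^{r-1}(Y_j-Z))=0$, we have $\sum_j\int\kappa\,d\mu_j=kJ$.
\end{proof}

Fix $p\ne2$, and let $r=p/2$ and $c=c(r)$. For $b_1,\dots,b_k\in M_n$ and $\omega=e^{2\pi i/k}$ we define the \emph{Clarkson defect}
$$\Delta(b_1,\dots,b_k)=\sgn(p-2)\Big(\frac1k\sum_{j=0}^{k-1}\Big\|\sum_l\omega^{lj}b_l\Big\|_p^p-\sum_l\|b_l\|_p^p\Big).$$
It vanishes when the $b_l$ are mutually orthogonal projections.

\begin{lemma}\label{clarkson}
We have $\Delta\ge0$. Suppose that $\theta\ge(ck\Delta)^{1/2}$, and put $\xi=|\sum b_l|^{p/2}$ and $\xi_l=|b_l|^{p/2}$. Then there is a POVM $(B_l)$ in $M_n$ with
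$$\|\xi B_l-\xi_l\|_2\le4\theta.$$
If also $\theta\le1$ and $\max\|b_l\|_p\le1$, then $\Tr(\xi_l\xi_m)\le16\theta$ for $l\ne m$.
\end{lemma}

\begin{proof}
Put $S=\sum b_l^*b_l$ and $\zeta=S^{r/2}$. We apply Lemma \ref{klein} to two families. The first consists of the matrices $|\sum_l\omega^{lj}b_l|^2$, whose mean is $S$. For the second, let $T$ be the column with entries $b_l$, let $U=\mathrm{diag}(\omega^l1_n)$, and take $U^jTT^*U^{-j}$. The mean is now $Z=\mathrm{diag}(b_lb_l^*)$. The two quantities $J$ add up to $\Delta$, so $\Delta\ge0$. From the first family we get $\|\xi-\zeta\|_2\le\theta$.

Write $T=WS^{1/2}$, where $W$ is an isometric column with entries $W_l$, and put $B_l=W_l^*W_l$. Then $(TT^*)^{r/2}=W\zeta W^*$ and $(TT^*)^{1/2}W=T$. The second family therefore gives
\begin{equation}\label{two}
\|W\zeta W^*-Z^{r/2}\|_2\le\theta,\qquad\|W\zeta-Z^{(r-1)/2}T\|_2\le\theta.
\end{equation}
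Let $b_l=u_l|b_l|$ with $u_l$ unitary. Multiply the first difference by $W$ on the right, and take the $l$th entries of both columns:
$$\|W_l\zeta-u_l\xi_lu_l^*W_l\|_2\le\theta,\qquad\|W_l\zeta-u_l\xi_l\|_2\le\theta.$$
It follows that $\|\xi_lu_l^*W_l-\xi_l\|_2\le2\theta$, and that $\zeta B_l=(W_l\zeta)^*W_l$ is within $\theta$ of $\xi_lu_l^*W_l$. Thus $\|\zeta B_l-\xi_l\|_2\le3\theta$, which proves the first estimate.

Since $Z$ is block diagonal, \eqref{two} also gives $\Tr(\zeta B_l\zeta B_m)=\|W_l\zeta W_m^*\|_2^2\le\theta^2$ for $l\ne m$. Under the additional hypotheses,
$\Tr(\xi_l\xi_m)\le\theta^2+3\theta+3\theta(1+3\theta)\le16\theta$.
\end{proof}

\section{Nonlocal games and the growth of the matrix level}

A \emph{constraint system} $\cG$ consists of nonempty finite sets $I$ and $O$ and a set $\Gamma$ of pairs of elements of $I\times O$. It is \emph{satisfiable} if some matrix algebra contains projections $P_v$, $v\in I\times O$, with $\sum_oP_{i,o}=1$ for each $i$ and $P_vP_w=0$ for $(v,w)\in\Gamma$. We define
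$$\ell_n(\cG)=\min\sum_{(v,w)\in\Gamma}\Tr(\xi B_v\xi B_w),$$
where $\xi\in M_n$ is positive with $\|\xi\|_2=1$, and $(B_{i,o})_o$ is a POVM in $M_n$ for each $i$. We use the theorem $\mathrm{MIP}^*=\mathrm{RE}$ in the following form.

\begin{theorem}[{\cite[\S12]{JNVWY}}]\label{mip}
There is an algorithm which assigns to each Turing machine $\mathsf M$ a constraint system $\cG(\mathsf M)$. If $\mathsf M$ halts on the empty tape, this system is satisfiable. Otherwise $\ell_n(\cG(\mathsf M))\ge1/2$ for all $n$.
\end{theorem}

To translate from \cite{JNVWY}, let $I$ and $O$ be the questions and answers of the game constructed there. Let $\Gamma$ consist of the losing pairs whose questions are asked with positive probability. In the halting case there is a perfect finite-dimensional projective strategy which is consistent, meaning that $(P_v\otimes1)\psi=(1\otimes P_v)\psi$. The $P_v$ then commute with the reduced density matrix of $\psi$, and their restrictions to its support satisfy the system. In the other case every finite-dimensional strategy loses with probability at least $1/2$. This applies to the strategy with state $\xi\in\mathbb C^n\otimes\mathbb C^n$ and measurements $B_v$ and $B_w^t$, whose losing probability is at most the sum defining $\ell_n$.

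The next argument is modelled on the self-referential constructions in \cite{JNVWY}.

\begin{lemma}\label{hard}
From $e$ one can compute a finite list of constraint systems, one of which is satisfiable and has $\ell_{\BB(e)}\ge1/2$.
\end{lemma}

\begin{proof}
The condition $\ell_n(\cG)\ge1/2$ is decidable, by Tarski's theorem on real closed fields. Given $\mathsf M$, Kleene's recursion theorem effectively provides a machine $\mathsf M'$ which acts as follows. It simulates $\mathsf M$. If $\mathsf M$ halts after $n$ steps, it computes $\cG(\mathsf M')$, and it halts precisely when $\ell_n(\cG(\mathsf M'))\ge1/2$.

Suppose that $\mathsf M$ halts after $n$ steps. If $\ell_n(\cG(\mathsf M'))<1/2$, then $\mathsf M'$ does not halt, contrary to Theorem \ref{mip}. So $\ell_n\ge1/2$, $\mathsf M'$ halts, and $\cG(\mathsf M')$ is satisfiable. We list $\cG(\mathsf M')$ for all $\mathsf M$ with at most $e$ states.
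\end{proof}

Given $\cG$, let $V$ be the space of $b\in\mathbb C^{I\times O}$ for which $\sum_ob_{i,o}$ does not depend on $i$. The \emph{blocks} of $\cG$ are the tuples $((i,o))_{o\in O}$ for $i\in I$, together with the pairs in $\Gamma$. Let $L$ be their total length. We embed $V$ into $\ell_p^L$ in two ways, assigning to a block $(v_1,\dots,v_k)$ the coordinates
$$(b_{v_l})_{1\le l\le k}\qquad\text{or}\qquad\Big(k^{-1/p}\sum_l\omega^{lj}b_{v_l}\Big)_{0\le j<k}.$$
If $p<2$, let $E$ be the image of the first embedding and $F$ that of the second. If $p>2$, exchange these names. Let $u:E\to F$ be induced by the identity of $V$. For $b\in M_n\otimes V$ we have
\begin{equation}\label{defect}
\|b\|_{S_p^n[E]}^p-\|b\|_{S_p^n[F]}^p=\sum_{\text{blocks}}\Delta(b_{v_1},\dots,b_{v_k})\ge0.
\end{equation}
If $\cG$ is satisfiable, this difference vanishes at $b=(P_v)$.

\begin{proposition}\label{sound}
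If $\ell_n(\cG)\ge1/2$, then $\|u\|_n^p\le1-\delta$, where $\delta=10^{-6}c^{-1}L^{-5}$.
\end{proposition}

\begin{proof}
Otherwise there is a $b$ of norm $1$ in $S_p^n[E]$ for which all the defects in \eqref{defect} are at most $\delta$. Lemma \ref{clarkson} applies to every block with $\theta=10^{-3}L^{-2}$. Put $\xi_v=|b_v|^{p/2}$ and $\xi=|\sum_ob_{i,o}|^{p/2}$, which does not depend on $i$. We have $\|\xi_v\|_2\le1$ for all $v$, and $\|\xi_v\|_2^2\ge1/2L$ for some $v$.

The blocks indexed by $I$ provide POVMs with $\|\xi B_v-\xi_v\|_2\le4\theta$. Hence $\|\xi\|_2\ge(2L)^{-1/2}-4\theta\ge(8L)^{-1/2}$. For $(v,w)\in\Gamma$ we have $\Tr(\xi_v\xi_w)\le16\theta$, and so
$$\Tr(\xi B_v\xi B_w)\le16\theta+4\theta+4\theta(1+4\theta)\le40\theta.$$
Normalizing $\xi$, we find that $\ell_n(\cG)\le8L\cdot L\cdot40\theta<1/2$, a contradiction.
\end{proof}

\begin{theorem}\label{lower}
Let $p\ne2$ and $C>1$. There is a computable function $\Phi$ such that the following hold for every $e$, with $n=\BB(e)$.
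\begin{itemize}
\item[(a)] Some mapping $U$ between subspaces of $\ell_p^{\Phi(e)}$ has $\|U\|_{cb}>C\|U\|_n$.
\item[(b)] Some subspace of $S_p$ of dimension at most $\Phi(e)$ has no linear embedding into $S_p^n$ with distortion at most $C$.
\end{itemize}
Consequently both $n_p$ and $m_p$ satisfy \eqref{growth}, and both eventually exceed every computable function of $d$.
\end{theorem}

\begin{proof}
Take a satisfiable $\cG$ with $\ell_n(\cG)\ge1/2$ from Lemma \ref{hard}, and consider $U=u^{\otimes t}$, which acts between subspaces of $\ell_p^{L^t}$. The $p$th power of the norm of $S_p^n[\ell_p^{L^t}]$ is a sum over coordinates. Applying $u$ in one variable at a time, with the other coordinates fixed, we get
$\|U\|_n\le\|u\|_n^t\le\exp(-t\delta/p)$.
This is less than $1/C$ for $t=t_0L^5$, where the integer $t_0$ depends only on $p$ and $C$. Thus $L^t$ has a computable bound $\Phi(e)$, whether or not $p$ and $C$ are computable.

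With $b=(P_v)$, the element $b^{\otimes t}$ has the same nonzero norm with respect to $E^{\otimes t}$ and $F^{\otimes t}$. Hence $\|U\|_{cb}\ge1$, which proves (a).

Let $Y$ be the span of the matrix coordinates of $b^{\otimes t}$, so that $\dim Y\le L^t$. Suppose that $T:Y\to S_p^n$ satisfies $\|y\|_p\le\|Ty\|_p\le C\|y\|_p$. Replacing $b^{\otimes t}$ by $(T\otimes\id)(b^{\otimes t})$ multiplies the first norm by at most $C$ and does not decrease the second. Then $\|U\|_n\ge1/C$, and this contradiction proves (b).

The upper bounds in \eqref{growth} are Theorem \ref{level} and Corollary \ref{embed}. Finally, we may take $\Phi$ strictly increasing. If $g$ is computable and nondecreasing, then $\BB(e)\ge g(\Phi(e+1))$ for large $e$. So $n_p(d,C)$ and $m_p(d,C)$ exceed $g(d)$ whenever $\Phi(e)\le d\le\Phi(e+1)$ with $e$ large.
\end{proof}

\section{Five-dimensional subspaces of preduals}

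We now take $p=1$ and show that the same growth occurs in a fixed dimension as $C\to1$. Fix a constraint system $\cG$. We write $O(t)$ for a quantity bounded by $t$ times an integer which is computable from $\cG$ and independent of the matrix size $n$. The first step reduces the number of variables to four.

\begin{lemma}\label{poly}
From $\cG$ one can compute rational polynomials $B_v$ in four noncommuting variables such that $(B_{i,o}(s))_o$ is a POVM for every $i$ and all self-adjoint contractive matrices $s=(s_1,\dots,s_4)$. If $\cG$ is satisfiable, there are self-adjoint unitary matrices $s$ with $B_v(s)B_w(s)=0$ for all $(v,w)\in\Gamma$.
\end{lemma}

\begin{proof}
Identify $I\times O$ with $\mathbb Z/K\mathbb Z$. Let $r_1,r_2\in M_K$ be the permutation matrices of $j\mapsto-j$ and $j\mapsto1-j$, and let $r_3=1-2e_{00}$. Since $r_2r_1$ is the shift, every matrix unit is an explicit polynomial in $r_1,r_2,r_3$. Given a solution $(P_v)$, put $s_k=r_k\otimes1$ for $k\le3$ and $s_4=\sum_ve_{vv}\otimes(2P_v-1)$. Then
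$$1\otimes P_v=\tfrac12\sum_j(e_{jv}\otimes1)(1+s_4)(e_{vj}\otimes1)=q_v(s)$$
for polynomials $q_v$ that do not depend on the solution.

Let $T_i=\sum_oq_{i,o}^*q_{i,o}$. Compute an integer $m\ge1$ with $\|T_i(s)\|\le2m$ for all self-adjoint contractions $s$. The polynomial $g(t)=(1-(t-1)/2m)^m$ has $g(1)=1$, and $tg(t)^2\le te^{1-t}\le1$ on $[0,2m]$. Hence
$$B_{i,o}=g(T_i)q_{i,o}^*q_{i,o}g(T_i)+|O|^{-1}\big(1-T_ig(T_i)^2\big)$$
always defines POVMs. At the tuple constructed above, $T_i=1$ and $B_v=1\otimes P_v$.
\end{proof}

We next express the resulting sum through trace norms. The use of cyclic matrices to extract moments is taken from \cite{S}.

\begin{lemma}\label{seminorms}
There are positive measures $\nu_\pm$ of mass $O(1)$, and matrix functions $A_0,\dots,A_4$ of size and norm $O(1)$, for which the seminorms
$$N_\pm(y)=\int\Big\|\sum_{k=0}^4A_k\otimes y_k\Big\|_1\,d\nu_\pm$$
have the following property. Let $\xi\in M_n$ be positive with $\|\xi\|_2=1$, let $s_0=1$, and let $s_1,\dots,s_4$ be self-adjoint contractions with $\|[\xi,s_k]\|_2\le\eta$. If $y_k=\xi s_k\xi$, then
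$$N_+(y)-N_-(y)=\sum_{(v,w)\in\Gamma}\Tr(\xi B_v(s)\xi B_w(s))+O(\eta).$$
\end{lemma}

\begin{proof}
For a positive matrix $\zeta$ and a self-adjoint matrix $w$ we have
\begin{equation}\label{abs}
0\le\Tr(\zeta^2|w|)-\|\zeta w\zeta\|_1\le2\|\zeta\|_2\|[\zeta,w]\|_2.
\end{equation}
The first inequality follows by writing $w=w_+-w_-$. For the second, diagonalize $w$ with eigenvalues $\lambda_i$, and let $\sigma$ be the diagonal matrix of their signs $\sigma_i=\pm1$. Then
$$\Tr(\zeta^2|w|)-\Tr(\zeta w\zeta\sigma)=\sum_{i,j}|\zeta_{ij}|^2(|\lambda_i|-\lambda_i\sigma_j)\le2\sum_{i,j}|\zeta_{ij}|^2|\lambda_i-\lambda_j|,$$
and we apply the Cauchy--Schwarz inequality.

The sum in the lemma equals $\re\Tr(\xi^2\sum_\Gamma B_v(s)B_w(s))+O(\eta)$. It thus suffices to represent $\re\Tr(\xi^2W)$ for each monomial $W=s_{k_1}\cdots s_{k_m}$ that occurs, and to combine the resulting signed measures on a disjoint union. Padding with $s_0$, we may assume that the monomials have a common length $m\ge2$.

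Put $H=\sum_{l\in\mathbb Z/m\mathbb Z}e_{l,l+1}\otimes s_{k_l}$ and $\zeta=1\otimes\xi$. The matrix $H^m$ is block diagonal, and its entries are the cyclic rotations of $W$. So $\Tr(\zeta^2H^m)=m\Tr(\xi^2W)+O(\eta)$. For $|z|=1$ the self-adjoint matrix $w_z=zH+\bar zH^*$ has norm at most $2$, and
$$\tfrac12(H^m+H^{*m})=\int_{\mathbb T}w_z^m\re(z^m)\,dz.$$
On $[-2,2]$ we can write $t^m=\int|t-\lambda|\,d\rho(\lambda)$. Here $\rho$ is $\frac12m(m-1)\lambda^{m-2}d\lambda$ on $[-2,2]$ plus two point masses at $\pm2$, which supply the affine part. By \eqref{abs},
$$\re\Tr(\xi^2W)=\frac1m\iint\|\zeta(w_z-\lambda)\zeta\|_1\re(z^m)\,d\rho(\lambda)\,dz+O(\eta).$$
Finally, $\zeta(w_z-\lambda)\zeta=\sum_kA_k(z,\lambda)\otimes y_k$, with $A_k(z,\lambda)\in M_m$ of norm at most $4$.
\end{proof}

For $y=(y_0,\dots,y_4)\in M_n^5$, put $b_k^\pm=(y_0\pm y_k)/2$ and
$$\alpha(y)=\sum_{k=1}^4(\|b_k^+\|_1+\|b_k^-\|_1),\qquad\beta(y)=\tfrac12\sum_{k=1}^4(\|y_0\|_1+\|y_k\|_1).$$
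Then $D(y):=\alpha(y)-\beta(y)=\sum_k\Delta(b_k^+,b_k^-)$, and the triangle inequality gives
\begin{equation}\label{size}
\|y_k\|_1\le\|b_k^+\|_1+\|b_k^-\|_1\le\|y_0\|_1+2D(y).
\end{equation}

\begin{lemma}\label{rigid}
Suppose that $y_0=\xi^2$ with $\xi\ge0$ and $\|\xi\|_2=1$, and that $D(y)\le\delta\le1$. Then there are self-adjoint contractions $s_k$ for which $\|y_k-\xi s_k\xi\|_1$ and $\|[\xi,s_k]\|_2$ are $O(\sqrt\delta)$.
\end{lemma}

\begin{proof}
Fix $k$ and drop it from the notation. By \eqref{size}, $\sum_\pm(\|b^\pm\|_1-\re\Tr b^\pm)\le2\delta$. If $b=v|b|$ with $v$ unitary, then $\|(v-1)|b|^{1/2}\|_2^2=2(\|b\|_1-\re\Tr b)$. It follows that $\|b^\pm-|b^\pm|\|_1=O(\sqrt\delta)$.

Lemma \ref{clarkson} gives a POVM $(B^+,B^-)$ with $\|\xi B^\pm-|b^\pm|^{1/2}\|_2=O(\sqrt\delta)$. Taking adjoints and products, we see that $\|[\xi,B^\pm]\|_2$ and $\||b^\pm|-\xi(B^\pm)^2\xi\|_1$ are $O(\sqrt\delta)$. Since $y_k=b^+-b^-$, we may take $s_k=B^+-B^-=(B^+)^2-(B^-)^2$.
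\end{proof}

\begin{theorem}
There is a computable function $\Phi$ such that for all $e$ and $q$,
$$\BB(e)<n_1\big(5,1+1/\Phi(e)\big),\qquad n_1(5,1+1/q)\le\BB(\Phi(q)).$$
\end{theorem}

\begin{proof}
The upper bound is contained in Theorem \ref{level}. Let $n=\BB(e)$, and take a satisfiable $\cG$ with $\ell_n(\cG)\ge1/2$ from Lemma \ref{hard}. All our seminorms are unchanged when the $y_k$ are multiplied on the left by a common unitary. By Lemmas \ref{poly}--\ref{rigid} and homogeneity, we can therefore compute a rational $\delta>0$ such that for $y\in M_n^5$,
$$D(y)\le\delta\|y_0\|_1\quad\Longrightarrow\quad N_+(y)-N_-(y)\ge\tfrac14\|y_0\|_1.$$
(If $y_0=0$, the hypothesis forces $y=0$ by \eqref{size}.) Using \eqref{size} again, we can compute an integer $\Lambda\ge1$ such that
$$D(y)>\delta\|y_0\|_1\quad\Longrightarrow\quad N_-(y)+\tfrac14\|y_0\|_1\le\Lambda D(y).$$

The formulas
$$\|y\|_E=\Lambda\alpha(y)+N_+(y),\qquad\|y\|_F=\Lambda\beta(y)+N_-(y)+\tfrac14\|y_0\|_1$$
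give the vector-valued trace norms, at every level, of two five-dimensional subspaces $E$ and $F$ of noncommutative $L^1$-spaces. Let $u:E\to F$ be the identity of $\mathbb C^5$. Then
$$\|y\|_F-\|y\|_E=\tfrac14\|y_0\|_1-\Lambda D(y)-\big(N_+(y)-N_-(y)\big).$$
In both of the cases above this is at most $0$, so $\|u\|_n\le1$.

Now take the self-adjoint unitaries $s_k$ of Lemma \ref{poly}, let $\xi$ be the positive scalar matrix with $\|\xi\|_2=1$, and put $y_k=\xi s_k\xi$. Then $D(y)=0$, and Lemma \ref{seminorms} with $\eta=0$ gives $N_+(y)=N_-(y)$. Hence $\|y\|_F=\|y\|_E+1/4$, while $\|y\|_E=O(1)$. We conclude that $\|u\|_{cb}>1+1/K$ for an integer $K$ computable from $\cG$. It remains to take $\Phi(e)$ at least as large as all the integers $K$ arising from the list in Lemma \ref{hard}.
\end{proof}

\end{document}
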